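\documentclass[12pt,reqno]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sa}{\mathsf{a}}
\let\div\relax
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Def}{Def}

\numberwithin{equation}{section}

\title[Non-uniqueness for the Landau--Lifshitz equation]{Non-uniqueness of finite energy solutions to the Landau--Lifshitz equation in planar domains}
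\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every smooth, bounded planar domain, we construct two distinct solutions of the undamped Landau--Lifshitz (Schr\"odinger map) equation with the same constant initial datum and the same applied field. The field is arbitrarily small in $L^1_tH^r_x$ for some $r>1$. Both solutions are continuous in $H^r$, have small energy, and satisfy the energy equality, so no bubbling is involved. Their difference is amplified by a sequence of unstable wave packets, each of which runs for a short distance along a convex piece of the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a smooth, bounded domain with outer normal $\nu$. The subject of this paper is the Landau--Lifshitz equation without damping,
\begin{equation}\label{eq:LL}\tag{LL}
\left\lbrace
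\begin{aligned}
\p_t u&=u\times(\Delta u+h) &&\text{in }\Omega\times(0,T),\\
\p_\nu u&=0 &&\text{on }\p\Omega\times(0,T).
\end{aligned}
\right.
\end{equation}
The magnetization $u$ takes values in the unit sphere $S^2\subset\R^3$, and $h$ is a given applied field. When $h=0$, this is the Schr\"odinger map equation.

Compactness arguments going back to~\cite{SSB,AS} provide a \emph{finite energy solution} for every initial datum $u_0\in H^1(\Omega;S^2)$ and every $h\in L^1_tH^1_x$. By this we mean an $S^2$-valued weak solution $u\in L^\infty_tH^1_x\cap C_tL^2_x$, with $u\times\Delta u$ read as $\p_j(u\times\p_ju)$, which obeys the energy inequality
\begin{equation}\label{eq:energy}
\frac12\int_\Omega|\nabla u(t)|^2\le\frac12\int_\Omega|\nabla u_0|^2+\int_0^t\!\!\int_\Omega\p_ju\cdot(u\times\p_jh).
\end{equation}
Dimension two is critical: the scaling of~\eqref{eq:LL} preserves both the energy and the norm $\|\nabla h\|_{L^1_tL^2_x}$.

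Whether finite energy solutions are unique in this dimension has, to our knowledge, remained open, with or without a field. We show that they are not, on any domain, even when the energy is arbitrarily small. Throughout, $r:=1+\frac1{200}$.

\begin{theorem}[Non-uniqueness of finite energy solutions]\label{thm:main}
Let $\Omega\subset\R^2$ be a smooth, bounded domain and $\delta>0$. There exist $T>0$, a field $h\in C^\infty(\overline\Omega\times(0,T])$ with $\|h\|_{L^1(0,T;H^r)}\le\delta$, and two finite energy solutions $u,\bar u\in C([0,T];H^r)$ of~\eqref{eq:LL} with field $h$ and initial datum $u_0\equiv e_3$, such that
\begin{equation*}
u\not\equiv\bar u\ \text{ on }\Omega\times(0,t)\quad\text{for every }t\in(0,T).
\end{equation*}
\end{theorem}

Both solutions satisfy~\eqref{eq:energy} with equality. Moreover, $\bar u$ is smooth for $t>0$, and $\|u(t)-\bar u(t)\|_{H^3}$ vanishes to infinite order at $t=0$. Since $r>1$, uniqueness fails even above the critical regularity. The field and the boundary are both essential to the proof. We do not settle the case $h=0$ or the case $\Omega=\R^2$.

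A count of dimensions explains the role of the boundary. The $L^2$ norm of a small perturbation of a solution $v$ grows at a rate of at most $|\nabla v|^2$. If $v$ is a wave packet of energy $\mathcal E$ occupying a rectangle with sides $\ell_1\ge\ell_2$, this rate is $\lambda=\mathcal E/(\ell_1\ell_2)$. In the interior, the packet spreads after time $\ell_2^2$. As $\lambda\ell_2^2\le\mathcal E$, a packet of small energy amplifies nothing. Near a convex piece of the boundary, which every bounded domain has, a packet of tangential frequency $N$ is instead held in a layer of width $\ell_2=N^{-2/3}$. It then survives for time $\ell_1^2$, and the small energy $\mathcal E\sim\ell_2/\ell_1$ is enough to double a perturbation. We take $\ell_1=N^{-13/20}$. The field which sustains the packet then costs $N^{-1/120}$ in $L^1_tH^1_x$ per doubling, so we can afford any power of $\log N$ doublings.

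The solution $\bar u$ consists of such packets, with $N=2^k$, switched on one after another in time intervals which accumulate at $t=0$. Two difficulties arise. First, a general domain has no symmetry, so there is no unstable eigenvalue, and the growth we need is too large to be read off from an approximate eigenfunction. We obtain it from an almost conserved quadratic form with one negative direction. Second, the output of each packet must excite the next one, although we know nothing about its shape beyond a bound on its frequency. Two weak pulses of the field, separated by a suitable delay, turn out to be enough for this.

\emph{Previous work}. Schr\"odinger maps with bounded gradient and sufficient Sobolev regularity are unique~\cite{McG}. On $\R^2$, smooth data of small energy give global smooth solutions~\cite{BIKT}, while larger data may blow up by bubbling~\cite{MRR}. For the equation with Gilbert damping, weak solutions with non-increasing energy are unique in two dimensions~\cite{Harpes}, and uniqueness fails in three dimensions~\cite{AS}. Whispering gallery modes were used in~\cite{BGT} to show that the cubic Schr\"odinger flow on the disc is not uniformly continuous at low regularity, and in~\cite{Iva} to exhibit a loss in Strichartz estimates near a convex boundary.

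The idea of sustaining an unstable background by a force in order to produce non-uniqueness is due to Vishik~\cite{Vishik}, and it was brought to the Navier--Stokes equations in~\cite{ABC}. Constructions in which a difference is handed from one scale to the next appear in~\cite{Palasek,HQSZ}. In Section~\ref{sec:nonlin} we use a device for quasilinear instability found in~\cite{BGS,AC}: Duhamel's formula is applied in $L^2$ with a loss of derivatives, which an energy estimate then recovers.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^2$ norm and $\langle a,b\rangle=\int a\bar b$. The space $H^2_\nu$ is the domain of the Neumann Laplacian, and $C^j$ norms are taken in space and time. Unless stated otherwise, constants $C,c>0$ depend only on $\Omega$.

A \emph{background} is a smooth solution $(v,h)$ of~\eqref{eq:LL}, on a time interval of length at most one, with $v_3\ge1/2$. Let $E$ be the image of $e_1+ie_2$ under the rotation about $e_3\times v$ which takes $e_3$ to $v$. Then $(v\times a)\cdot E=i\,a\cdot E$ for $a\in\R^3$, and
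\begin{equation*}
\p_mE=iA_mE-\Psi_mv,\qquad \Psi_m=\p_mv\cdot E,\qquad m\in\{t,1,2\},
\end{equation*}
with $A_m$ real. Put $A=(A_1,A_2)$, $\Psi=(\Psi_1,\Psi_2)$, and $D=\nabla-iA$. Suppose that $w\perp v$, and let $\psi=w\cdot E$. Then $\Delta w\cdot E=D_jD_j\psi-\Re(\bar\psi\Psi_j)\Psi_j$. Since $\Delta v\cdot v=-|\Psi|^2$, we find
\begin{equation}\label{eq:frame}
\big(\p_tw-v\times\Delta w-w\times(\Delta v+h)\big)\cdot E=\p_t\psi+i\cL\psi,
\end{equation}
where
\begin{equation*}
\cL\psi=-D_jD_j\psi-\big(A_t+\tfrac12|\Psi|^2-h\cdot v\big)\psi+\tfrac12(\Psi_1^2+\Psi_2^2)\bar\psi .
\end{equation*}
The linearized equation is therefore
\begin{equation}\label{eq:lin}
i\p_t\psi=\cL\psi,\qquad\p_\nu\psi=0 .
\end{equation}
We have $A\cdot\nu=0$ on $\p\Omega$. Hence the real-linear operator $\cL$ has the fixed domain $H^2_\nu$ and is symmetric for $\Re\langle\cdot,\cdot\rangle$, and~\eqref{eq:lin} has a solution operator $S(t,t')$ on $L^2$ which preserves $H^1$ and $H^2_\nu$. Let $\cH_t$ be the quadratic form of $\cL$ on $H^1$. For solutions $\psi$ of~\eqref{eq:lin} and smooth $G$ with $\p_\nu G=0$,
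\begin{gather}
\Big|\frac d{dt}\|\psi\|\Big|\le\|\nabla v\|_{L^\infty}^2\|\psi\|,\label{eq:L2}\\
\frac d{dt}\Im\langle\psi,G\rangle=\Re\langle\psi,i\p_tG-\cL G\rangle.\label{eq:sympl}
\end{gather}
In particular, $\Im\langle\psi,\zeta\rangle$ is constant for any two solutions $\psi,\zeta$. Also $\frac d{dt}\cH_t(\psi)=(\p_t\cH_t)(\psi)$, and this form contains at most one derivative. So if $P\ge2$ and $\|v\|_{C^4}+\|h\|_{C^2}\le P$, then for any $t'$,
\begin{equation}\label{eq:H1}
\sup_t\|\psi\|_{H^1}\le P^C\big(\|\psi(t')\|_{H^1}+\sup_t\|\psi\|\big).
\end{equation}

We now define the packets. At a point of $\p\Omega$ farthest from the origin, the curvature is positive. After rescaling $\Omega$, we may assume that it equals $1/2$. Near this point we use the arclength $s$ along $\p\Omega$ and the distance $y$ to $\p\Omega$ as coordinates. The metric is $g^2ds^2+dy^2$, where $g=1-\kappa(s)y$ and $\kappa(0)=1/2$.

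Let $\sa>0$ be the $L^2$-normalized ground state of $-\p_y^2+y$ on $\R_+$ with $\sa'(0)=0$, and let $\mathsf e$ be its eigenvalue. This is a shifted Airy function, and it decays exponentially with all its derivatives. For a large integer $k$, set
\begin{equation*}
N=2^k,\quad\lambda=N^{13/10},\quad\sigma=N^{-1/6},\quad\mathsf e_N=\mathsf eN^{4/3},\quad T_k=k^{11/2}/\lambda .
\end{equation*}
The symbol $o(\cdot)$ refers to $k\to\infty$, uniformly in everything else.

Fix $\chi\in C_c^\infty((-2,2)^2;[0,1])$, even in each variable, with $\chi=1$ on $[-1,1]^2$. Replacing $\chi$ by $1-(1-\chi)^8$, we arrange that
\begin{equation}\label{eq:flat}
|\nabla\chi|\le C(1-\chi)^{7/8}.
\end{equation}
Fix also a smooth $\eta\colon\R\to[0,1]$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Write $s'=s-2Nt$ and $\chi'=\chi(8s'/\sigma,8y/\sigma)$, and define $c_0>0$ by $c_0^2\int\sa^4=4$. The \emph{packet} with stopping time $t_*\in[0,T_k]$ and phase $\varphi_0\in[0,2\pi]$ is
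\begin{equation}\label{eq:packet}
\begin{aligned}
v&=(\sin\vartheta\cos\varphi,\ \sin\vartheta\sin\varphi,\ \cos\vartheta),\\
\varphi&=Ns-\omega t+\varphi_0,\qquad\omega=N^2+\mathsf e_N-2\lambda,\\
\vartheta&=c_0N^{-1}\sqrt\lambda\;\eta(\lambda t)\,\eta(\lambda(t_*-t))\sech(\sqrt\lambda s')\,\sa(N^{2/3}y)\,\chi',\\
h&=-\big(v\times\p_tv+\Delta v+|\nabla v|^2v\big).
\end{aligned}
\end{equation}
This is a background with $h\cdot v=0$. As $NT_k=o(\sigma)$, it equals $(e_3,0)$ unless $|s|,y\le\sigma/2$ and $-1/\lambda\le t\le t_*+1/\lambda$. Its coefficients are
\begin{equation*}
A_m=(1-\cos\vartheta)\p_m\varphi,\qquad\Psi_m=e^{i\varphi}(\p_m\vartheta+i\sin\vartheta\,\p_m\varphi).
\end{equation*}
With $\rho:=N^2\vartheta^2=O(\lambda)$, this gives the pointwise expansions
\begin{equation}\label{eq:coeff}
\begin{gathered}
|A|\le C\lambda/N,\qquad\div A=o(\lambda),\qquad 2NA\cdot\p_s=\rho+o(\lambda),\\
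A_t=-\tfrac12\rho+o(\lambda),\qquad|\Psi|^2=\rho+o(\lambda),\qquad\Psi_1^2+\Psi_2^2=-\rho e^{2i\varphi}+o(\lambda).
\end{gathered}
\end{equation}

We need one more computation. On the support of $\chi'$ we have $g^{-2}=1+y+O(\sigma y)$. Hence, for $f=f(s',y)$ supported there,
\begin{multline*}
e^{-i\varphi}(i\p_t+\Delta)(e^{i\varphi}f)=f_{ss}-2\lambda f+\big[f_{yy}-N^2yf+\mathsf e_Nf\big]\\
+O\big(\sigma N^2y|f|+Ny|f_s|+y|f_{ss}|+|f_y|\big).
\end{multline*}
Take $f=\sech^l(\sqrt\lambda s')\,\sa(N^{2/3}y)\,\chi'$ with $l\in\{1,2\}$. The bracket then vanishes, up to exponentially small terms from the cutoff. Each further spatial derivative costs at most a factor $N$, so
\begin{equation}\label{eq:quasi}
\big\|(i\p_t+\Delta)(e^{i\varphi}f)-e^{i\varphi}(f_{ss}-2\lambda f)\big\|_{H^j}\le CN^{j+7/6}\|f\|,\qquad j=0,1,2.
\end{equation}
Note that $N^{7/6}=o(\lambda)$.

It is convenient to express the instability of the packet through a \emph{decaying} solution $\zeta$. Since $\Im\langle\psi,\zeta\rangle$ is conserved, every solution $\psi$ which pairs with $\zeta$ must grow.

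\begin{proposition}[Unstable packet]\label{pro:unstable}
Let $k$ be large, $t_*=T_k$, and $\varphi_0=0$. Then~\eqref{eq:lin} has a solution $\zeta$ with
\begin{equation*}
\|\zeta(-1/\lambda)\|=1,\qquad\|\zeta(-1/\lambda)\|_{H^1}\le N^C,\qquad\|\zeta(T_k)\|\le e^{-ck^{11/2}}.
\end{equation*}
\end{proposition}

\begin{proof}
We use a localized version of the energy--momentum functional familiar from the theory of solitary waves~\cite{GSS}. Until the last lines of the proof, $t\in[0,T_k]$, where both factors $\eta$ equal one. Let $X=\chi(s/\sigma,y/\sigma)\p_s$. This vector field is tangent to $\p\Omega$ and has length $\chi g\le1$. Define
\begin{align*}
Q_0(\psi)&=\int|\nabla\psi-iNX\psi|^2+N^2(1-|X|^2)|\psi|^2,\\
\lambda\|\psi\|_*^2&=Q_0(\psi)+(2\lambda-\mathsf e_N)\|\psi\|^2,\\
\cQ_t(\psi)&=\cH_t(\psi)-2N\Im\int\bar\psi\,X\cdot\nabla\psi+(2N^2-\omega)\|\psi\|^2 .
\end{align*}
Expanding the square gives $\cQ_t(\psi)=\lambda\|\psi\|_*^2+\cH_t(\psi)-\|\nabla\psi\|^2$.

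\medskip
\textbf{Step 1. [Reduction to one dimension]}
We first claim that
\begin{equation}\label{eq:lower}
Q_0(\psi)\ge(\mathsf e_N-o(\lambda))\|\psi\|^2\qquad\text{for all }\psi\in H^1 .
\end{equation}
Outside the rectangle $\{|s|,y\le2\sigma\}$, the integrand of $Q_0$ is at least $N^2|\psi|^2$. Inside, it is at least $|\p_y\psi|^2+(1-C\sigma)N^2y|\psi|^2$, and the area element is $(1+O(\sigma))\,ds\,dy$. Since $N^2\sigma\gg\mathsf e_N$, a quadratic partition of unity at scale $\sigma$ shows that the lowest Neumann eigenvalue of $-\p_y^2+N^2y$ on $(0,2\sigma)$ is at least $\mathsf e_N-C\sigma^{-2}$. As $\sigma\mathsf e_N+\sigma^{-2}=o(\lambda)$, the claim follows. Consequently,
\begin{equation}\label{eq:norms}
\|\psi\|\le\|\psi\|_*,\qquad Q_0(\psi)\le CN^{4/3}\|\psi\|_*^2,\qquad\|\psi\|_{H^1}\le CN\|\psi\|_* .
\end{equation}

Choose $\chi_1^2+\chi_2^2=1$ with gradients $O(1/\sigma)$, where $\chi_1=1$ on $\{|s|,y\le\sigma/2\}$ and $\chi_1$ is supported in $\{|s|,y\le\sigma\}$. Then
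\begin{equation*}
Q_0(\psi)=Q_0(\chi_1\psi)+Q_0(\chi_2\psi)+O(\sigma^{-2})\|\psi\|^2 .
\end{equation*}
Regard $f=e^{-i\varphi}\chi_1\psi$ as a function on the flat half-plane $\{y>0\}$. We have
\begin{align*}
Q_0(\chi_1\psi)&=\int\big(|f_y|^2+g^{-2}|f_s+iN(1-g^2)f|^2+N^2(1-g^2)|f|^2\big)\,g\,ds\,dy\\
&=(1+O(\sqrt\sigma))\int\big(|f_y|^2+|f_s|^2+N^2y|f|^2\big)\,ds\,dy,
\end{align*}
because $Ny|f||f_s|\le\sqrt\sigma\,(N^2y|f|^2+|f_s|^2)$ for $y\le\sigma$. By~\eqref{eq:norms}, the error here is $O(N^{5/4})\|\psi\|_*^2=o(\lambda)\|\psi\|_*^2$. Let $\sa_N(y)=N^{1/3}\sa(N^{2/3}y)$ and write $f=p(s)\sa_N(y)+f^\perp$, with $f^\perp(s,\cdot)$ orthogonal to $\sa_N$. Using the spectral gap in $y$, and~\eqref{eq:lower} for $\chi_2\psi$, we get
\begin{equation}\label{eq:reduce}
\lambda\|\psi\|_*^2\ge\|p_s\|^2+cN^{4/3}\|f^\perp\|^2+2\lambda\|\psi\|^2-o(\lambda)\|\psi\|_*^2 .
\end{equation}
In particular, $\|f^\perp\|=o(1)\|\psi\|_*$.

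Next consider $\cH_t(\psi)-\|\nabla\psi\|^2$. In its first order term $-2\int A\cdot\Im(\bar\psi\nabla\psi)$ we may replace $\nabla\psi$ by $iNX\psi$, at the cost of $C\lambda N^{-1/3}\|\psi\|_*^2$. Thus~\eqref{eq:coeff} gives, up to errors $o(\lambda)\|\psi\|_*^2$,
\begin{equation}\label{eq:pot}
\begin{aligned}
\cH_t(\psi)-\|\nabla\psi\|^2&=-\int\rho\big(\tfrac32(\Re f)^2+\tfrac12(\Im f)^2\big)\,ds\,dy\\
&=-\lambda\int\sech^2(\sqrt\lambda s')\big(6(\Re p)^2+2(\Im p)^2\big)\,ds .
\end{aligned}
\end{equation}

\medskip
\textbf{Step 2. [One negative direction]}
Let $\gamma$ be the positive multiple of $\sech^2(\sqrt\lambda s')$ with unit norm in $L^2(\R)$. Set
\begin{equation*}
G=e^{i\varphi}\gamma\,\sa_N\chi',\qquad\alpha+i\beta=\langle\psi,G\rangle=\int p\gamma\,ds+o(1)\|\psi\|.
\end{equation*}
The spectra of the P\"oschl--Teller operators in~\eqref{eq:pot} are classical. The operator $-\p_s^2-6\lambda\sech^2(\sqrt\lambda s')$ has the eigenfunction $\gamma$ with eigenvalue $-4\lambda$, and it is at least $-\lambda$ on $\gamma^\perp$. The operator $-\p_s^2-2\lambda\sech^2(\sqrt\lambda s')$ is at least $-\lambda$. Adding~\eqref{eq:reduce} and~\eqref{eq:pot}, we obtain
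\begin{equation*}
\cQ_t(\psi)\ge\lambda\|\psi\|^2-3\lambda\alpha^2-o(\lambda)\|\psi\|_*^2 .
\end{equation*}
By~\eqref{eq:pot} alone, $\cQ_t(\psi)\ge\frac\lambda2\|\psi\|_*^2-C\lambda\|\psi\|^2$. A convex combination of the two bounds yields $c_1>0$ such that
\begin{equation}\label{eq:coercive}
\cQ_t(\psi)\ge2c_1\lambda\|\psi\|_*^2-3\lambda\alpha^2 .
\end{equation}
For multiples of $G$, we have $\chi_2\psi=0$ and $f^\perp$ is exponentially small, so Step~1 computes $\cQ_t$ up to $o(\lambda)$. This gives $\cQ_t((1-ic_2)G)=\lambda(-2+O(c_2^2)+o(1))$. We fix $c_2>0$ so that this is negative for large $k$.

\medskip
\textbf{Step 3. [Evolution of $\beta$ and $\cQ$]}
\emph{Every $H^2_\nu$ solution of~\eqref{eq:lin} satisfies}
\begin{equation}\label{eq:evol}
\frac{d\beta}{dt}=2\lambda\alpha+o(\lambda)\|\psi\|_*,\qquad\frac d{dt}\cQ_t(\psi)=o(\lambda^2)\|\psi\|_*^2 .
\end{equation}

By~\eqref{eq:coeff}, $\cL G=-\Delta G-\frac32\rho G+o(\lambda)$ in $L^2$. With~\eqref{eq:quasi}, this gives
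\begin{equation*}
i\p_tG-\cL G=e^{i\varphi}\chi'\big(\p_s^2-2\lambda+\tfrac32\rho\big)\gamma\,\sa_N+o(\lambda)\quad\text{in }L^2 .
\end{equation*}
Insert this into~\eqref{eq:sympl}. The contribution of $f^\perp$ is $o(\lambda)\|\psi\|_*$. In the remaining term, integration in $y$ replaces $\frac32\rho$ by $6\lambda\sech^2(\sqrt\lambda s')$. The eigenvalue equation for $\gamma$ now gives the first identity.

For the second, let $\cK=-2iN(X\cdot\nabla+\frac12\div X)-(2N^2-\omega)$, so that $\cQ_t(\psi)=\cH_t(\psi)-\langle\cK\psi,\psi\rangle$. Since $\frac d{dt}\langle\cK\psi,\psi\rangle=2\Re\langle i\cK\psi,\cL\psi\rangle$, we have
\begin{equation*}
\frac d{dt}\cQ_t(\psi(t))=\frac d{d\tau}\Big|_{\tau=0}\cH_{t+\tau}\big(e^{-i\tau\cK}\psi(t)\big).
\end{equation*}
The operator $e^{-i\tau\cK}$ transports a function by the flow of $2NX$ and multiplies it by $e^{i\tau(2N^2-\omega)}$ and by the square root of the Jacobian. Near the packet, $X=\p_s$. Hence the same flow carries the function $A_t$ and the one-form $A$ at time $t$ to their values at time $t+\tau$. It does the same for the one-form $\Psi$, up to the same phase factor. After a change of variables, only the metric and the gradient of the Jacobian depend on $\tau$. Writing $\Def X$ for the symmetric part of $\nabla X$, we conclude that
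\begin{equation*}
\Big|\frac d{dt}\cQ_t(\psi)\Big|\le CN\int|\Def X|\big(|D\psi|^2+|\Psi|^2|\psi|^2\big)+|\nabla\div X|\,|\psi|\,|D\psi| .
\end{equation*}
The last term contributes at most $CN^2\sigma^{-2}\|\psi\|_*^2=CN^{7/3}\|\psi\|_*^2$. On the support of $X$ we have $|\Def\p_s|\le Cy$ and $1-|X|^2\ge\max(1-\chi,cy)$. So~\eqref{eq:flat} implies
\begin{equation*}
|\Def X|\le C\sigma^{-1}(1-|X|^2)^{7/8}\le CN^{1/4}\big(1-|X|^2+N^{-2/3}\big).
\end{equation*}
Moreover, $|D\psi|^2+|\Psi|^2|\psi|^2\le C|\nabla\psi-iNX\psi|^2+CN^2|\psi|^2$. The first term therefore contributes at most
\begin{equation*}
CN^{5/4}\big(Q_0(\psi)+N^{4/3}\|\psi\|^2\big)\le CN^{31/12}\|\psi\|_*^2 .
\end{equation*}
Since $31/12<13/5$, this proves~\eqref{eq:evol}.

\medskip
\textbf{Step 4. [Growth backward in time]}
Let $\psi$ solve~\eqref{eq:lin} with $\psi(T_k)=(1-ic_2)G(T_k)$, and put $B(t)=1+\lambda\int_t^{T_k}\|\psi\|$. Consider the largest interval $[t_0,T_k]\subset[0,T_k]$ on which
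\begin{equation}\label{eq:boot}
\cQ_t(\psi)\le c_1\lambda\|\psi\|_*^2 .
\end{equation}
There,~\eqref{eq:coercive} gives $\|\psi\|_*\le C|\alpha|\le C\|\psi\|$. The solution never vanishes, so $\alpha$ stays positive, and $d\beta/dt\ge c\lambda\|\psi\|$ by~\eqref{eq:evol}. As $\beta(T_k)=-c_2+o(1)$, we get $-\beta\ge cB$, and hence $\|\psi\|\ge cB$. Conversely, $\|\psi\|\le CB$ by~\eqref{eq:L2}. Since $\cQ$ is negative at time $T_k$,
\begin{equation*}
\cQ_t(\psi(t))\le o(\lambda^2)\int_t^{T_k}\|\psi\|^2\le o(\lambda)B(t)^2\le o(\lambda)\|\psi(t)\|^2 .
\end{equation*}
This improves~\eqref{eq:boot}, so $t_0=0$. Now $-dB/dt\ge c\lambda B$, which gives $\|\psi(0)\|\ge ce^{c\lambda T_k}$. By~\eqref{eq:norms}, also $\|\psi(0)\|_{H^1}\le CN\|\psi(0)\|$. Finally, continue $\psi$ to $[-1/\lambda,0]$. By~\eqref{eq:L2}, its $L^2$ norm changes by a bounded factor there, and~\eqref{eq:H1} controls its $H^1$ norm. We take $\zeta=\psi/\|\psi(-1/\lambda)\|$.
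\end{proof}

\begin{lemma}[Size of the field]\label{lem:field}
For large $k$, every packet~\eqref{eq:packet} satisfies $\|\nabla v\|_{L^\infty}^2\le C\lambda$, $\|v\|_{C^4}+\|h\|_{C^2}\le N^C$, and
\begin{equation*}
\|h\|_{L^1_tH^r_x}+\|v-e_3\|_{L^\infty_tH^r_x}\le Ck^{11/2}N^{-1/300}.
\end{equation*}
\end{lemma}

\begin{proof}
The map $v$ is a fixed smooth function of $z=\vartheta e^{i\varphi}$, with $v_1+iv_2=z+O(|z|^3)$ and $v_3=1+O(|z|^2)$. We have $|z|\le C\sqrt\lambda/N$ and $\|z\|\le C\lambda^{1/4}N^{-4/3}=CN^{-1-1/120}$. In these bounds, a space derivative costs $N$ and a time derivative costs $N^2$. This proves the claims on $v$ and the $C^2$ bound on $h$.

Next, $h_1+ih_2$ equals $-(i\p_t+\Delta)z$ plus terms which are at least cubic in $z$ and contain two space derivatives or one time derivative. The component $h_3$ is determined by $h\cdot v=0$. By~\eqref{eq:quasi}, and since the factors $\eta$ have time derivatives $O(\lambda)$, we get $\|h(t)\|_{H^j}\le C\lambda N^{j-1-1/120}$ for $j=1,2$. It remains to interpolate and to integrate over an interval of length at most $T_k+2/\lambda$.
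\end{proof}

\subsection{Strategy}
Set
\begin{equation*}
t_k=2\sum_{j\ge k}j^{-2},\qquad I_k=[t_{k+1},t_k],\qquad\eps_k=e^{-k^6}.
\end{equation*}
On $I_k$, the difference between our two solutions will grow from size $\eps_{k+1}$ to size $\eps_k$. We choose the background on $I_k$ after inspecting the difference at time $t_{k+1}$. Making it pair with the solution $\zeta$ of Proposition~\ref{pro:unstable} loses a factor $e^{Ck^4}$, which the packet more than recovers. The packet is switched off once the desired size is reached. This ensures that the difference is never much larger during $I_k$ than at its end, which keeps its frequency below a fixed power of $N$. Nonlinear terms are negligible because $e^{Ck^{11/2}}\eps_k\ll1$. We start the procedure at $k=n$ and let $n\to\infty$.

\section{Linear theory}\label{sec:linear}

The goal of this section is to amplify an arbitrary datum of moderate frequency by a prescribed factor. Recall that $N=2^k$.

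\begin{proposition}[Amplification]\label{pro:amplify}
There are constants $C_0,C_1\ge1$, depending only on $\Omega$, with the following property. Let $M\ge1$, let $k$ be large depending on $M$, and suppose that
\begin{equation*}
\|a\|=1,\qquad\|a\|_{H^1}\le N^M,\qquad C_0\le\Gamma\le e^{8k^5}.
\end{equation*}
Then there is a background $(v,h)$ on $I_k$, equal to $(e_3,0)$ near both endpoints, such that
\begin{gather}
\sup_{t\in I_k}\|S(t,t_{k+1})a\|\le C_0\Gamma,\qquad\|S(t_k,t_{k+1})a\|\ge\Gamma/C_0,\label{eq:gain}\\
\|h\|_{L^1_tH^r_x}+\|v-e_3\|_{L^\infty_tH^r_x}\le N^{-1/400},\label{eq:cost}\\
\|v\|_{C^4}+\|h\|_{C^2}\le N^{C_1},\qquad\int_{I_k}\|\nabla v\|_{L^\infty}^2\,dt\le C_1k^{11/2}.\label{eq:crude}
\end{gather}
For fixed $k$ and $M$, these backgrounds lie in a compact subset of $C^\infty(\overline\Omega\times I_k)$.
\end{proposition}

\begin{proof}
For every smooth real function $V$, the pair $(e_3,Ve_3)$ is a background, with $\cL=-\Delta+V$. Only such backgrounds are used in the first two steps.

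\medskip
\textbf{Step 1. [A single pulse]}
\emph{Let $K$ be large, and let $a,b$ be unit vectors in $L^2$ with $H^1$ norms at most $K$ and $\int|a||b|\ge1/K$. Put $\tau=K^{-14}$. There is $V\in C_c^\infty(\overline\Omega\times(0,\tau))$ such that $\|V\|_{C^2}\le1/K$ and $|\langle S(\tau,0)a,b\rangle|\ge K^{-50}$.}

Extend $a\bar b$ by zero to a fixed flat torus containing $\overline\Omega$. By the trace theorem, its total variation is at most $CK$. Convolve it with an approximate identity at scale $cK^{-2}$ whose Fourier transform has compact support. The result is a trigonometric polynomial with frequencies $|\xi|\le CK^2$, and its $L^1$ norm is at least $1/(2K)$. Hence one of the functions $V_0=\cos(\xi\cdot x)$ or $V_0=\sin(\xi\cdot x)$, with $|\xi|\le CK^2$, satisfies $|\int V_0a\bar b|\ge cK^{-5}$.

Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi=1$, and let $V=\pm K^{-30}\phi(t/\tau)V_0$. For $|t|\le\tau$, the Neumann group $e^{it\Delta}$ moves $a$ and $b$ by at most $C\sqrt\tau K=CK^{-6}$ in $L^2$. Duhamel's formula thus gives
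\begin{equation*}
\langle S(\tau,0)a,b\rangle=\langle e^{i\tau\Delta}a,b\rangle\mp iK^{-44}\Big(\int V_0a\bar b+O(K^{-6})\Big).
\end{equation*}
One of the two signs has the required property.

\medskip
\textbf{Step 2. [Two pulses and a delay]}
\emph{Let $a$ be as in the proposition, and let $b=\zeta(-1/\lambda)$ be given by Proposition~\ref{pro:unstable}. In time at most $\frac32k^{-2}$, a potential with $\|V\|_{C^2}\le1/N$ takes $a$ to a unit vector $a_2$ with $|\langle a_2,b\rangle|\ge e^{-C_Mk^4}$.}

Here $C_M$ denotes constants which may depend on $M$. Let $b_0=|\Omega|^{-1/2}$. Nash's inequality $\|f\|^2\le C\|f\|_{L^1}\|f\|_{H^1}$ shows that $\int|a|b_0$ and $\int|b|b_0$ are at least $N^{-C_M}$. Apply Step~1 to $a$ and $b_0$, with $K=N^{C_M}$. We reach a unit vector $a_1$ with $|\langle a_1,b_0\rangle|\ge N^{-C_M}$, and $\|a_1\|_{H^1}\le N^{C_M}$ by~\eqref{eq:H1}.

The function $F(z)=\langle e^{iz\Delta}a_1,|b|\rangle$ is holomorphic for $\Im z<0$, continuous up to the real axis, and bounded by one. Since $\Omega$ is connected,
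\begin{equation*}
F(-iY)=\langle a_1,b_0\rangle\langle b_0,|b|\rangle+O(e^{-cY}),\qquad Y>0.
\end{equation*}
So $|F(-iY)|\ge e^{-C_Mk}$ for some $Y\in[1,C_Mk]$. Seen from $-iY$, the segment $[0,k^{-2}]$ has harmonic measure at least $1/(C_Mk^3)$. As $\log|F|$ is subharmonic and non-positive, there is $t'\in[0,k^{-2}]$ with
\begin{equation*}
\int|e^{it'\Delta}a_1|\,|b|\ge|F(t')|\ge e^{-C_Mk^4}.
\end{equation*}
We wait for time $t'$ with $V=0$, which does not change the $H^1$ norm. Then we apply Step~1 to $e^{it'\Delta}a_1$ and $b$, with $K=e^{C_Mk^4}$.

\medskip
\textbf{Step 3. [The packet]}
Begin Step~2 at time $t_{k+1}$, and translate time so that it ends at $t=-1/\lambda$. For the packet with phase $\varphi_0$, the function $e^{i\varphi_0}\zeta$ solves~\eqref{eq:lin}. Choose $\varphi_0$ so that $\Im\langle a_2,e^{i\varphi_0}b\rangle=|\langle a_2,b\rangle|$. Take $t_*=T_k$ for the moment, and let $\psi$ be the solution with $\psi(-1/\lambda)=a_2$. The pairing with $e^{i\varphi_0}\zeta$ is conserved, so
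\begin{equation*}
\|\psi(T_k)\|\ge e^{ck^{11/2}-C_Mk^4}>\Gamma .
\end{equation*}
By~\eqref{eq:L2}, the $L^2$ norm changes by at most a fixed factor $C_0$ over any time interval of length $1/\lambda$. In particular, $\|\psi\|\le C_0\le\Gamma$ on $[-1/\lambda,0]$. Now redefine $t_*$ as the first time in $[0,T_k]$ at which $\|\psi\|=\Gamma$. This does not alter the packet before $t_*$. After $t_*+1/\lambda$, the background is $(e_3,0)$ and the norm is constant. This proves~\eqref{eq:gain}.

The total duration is less than $2k^{-2}=|I_k|$. The bounds~\eqref{eq:cost} and~\eqref{eq:crude} follow from Lemma~\ref{lem:field} and $\|V\|_{C^2}\le1/N$. Finally, the background is determined by finitely many choices of pulses and by the parameters $t',\varphi_0,t_*$, which range over compact intervals.
\end{proof}

\section{Nonlinear theory}\label{sec:nonlin}

In order to compute with smooth solutions, we add a small Gilbert damping $\mu>0$. Given a background $(v,h)$, consider
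\begin{equation}\label{eq:damped}
\p_tu=u\times(\Delta u+h+\mu\,v\times\Delta v)+\mu(\Delta u+|\nabla u|^2u),\qquad\p_\nu u=0 .
\end{equation}
The correction to $h$ makes $v$ itself a solution. The principal part of~\eqref{eq:damped} is $\p_j((\mu+u\times)\p_ju)$, which is uniformly parabolic. We use the following consequence of the classical local theory~\cite{Amann}; see also~\cite{CF}. If the datum is a constant in $S^2$ and the background is $(e_3,0)$ near the initial time, then~\eqref{eq:damped} has a unique smooth $S^2$-valued solution, which continues for as long as its $H^3$ norm stays bounded.

The next estimate bounds higher derivatives of a difference by its $L^2$ norm. Its point is that the constant is polynomial, rather than exponential, in the size of the background.

\begin{lemma}[Recovery of derivatives]\label{lem:H3}
There is a constant $C_2$ with the following property. Let $(v,h)$ be a background on $[t',t'']$ with $\|v\|_{C^4}+\|h\|_{C^2}\le P$, where $P\ge2$. Let $u$ be a smooth $S^2$-valued solution of~\eqref{eq:damped} with $\mu\le P^{-C_2}$. If $w=u-v$ satisfies $\|w\|_{H^3}\le1$ on $[t',t'']$, then
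\begin{equation*}
\sup_{[t',t'']}\|w\|_{H^3}\le P^{C_2}\Big(\|w(t')\|_{H^3}+\sup_{[t',t'']}\|w\|\Big).
\end{equation*}
\end{lemma}

\begin{proof}
Dots denote time derivatives, $\lesssim$ hides a factor $P^C$, and $[w]=|w|+|\nabla w|+|\nabla^2w|$. Note that $|\nabla w|\le C$. We have
\begin{equation}\label{eq:w}
\dot w=u\times\Delta w+w\times H+\mu\Delta w+\mu R,
\end{equation}
where $H=\Delta v+h+\mu\,v\times\Delta v$ and $R=|\nabla u|^2u-|\nabla v|^2v$. It follows that
\begin{equation}\label{eq:pointwise}
|\dot w|+|\p_j\dot w-(\mu+u\times)\p_j\Delta w|\lesssim[w],\qquad|\dot R|\lesssim|\nabla\dot w|+[w].
\end{equation}
The constraint $|u|=1$ gives $u\cdot\p_j\Delta u=-\p_j|\nabla u|^2-\p_ju\cdot\Delta u$ and $u\cdot\p_j\dot u=-\p_ju\cdot\dot u$. Subtracting the same identities for $v$, we see that the normal components are of lower order:
\begin{equation}\label{eq:normal}
|u\cdot\p_j\Delta w|+|u\cdot\p_j\dot w|\lesssim[w].
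\end{equation}
Let $Y=\|\nabla\dot w\|$. By~\eqref{eq:pointwise} and~\eqref{eq:normal}, $\|\nabla\Delta w\|\le CY+P^C\|w\|_{H^2}$. Elliptic regularity and interpolation then give
\begin{equation}\label{eq:equiv}
\|w\|_{H^3}\le CY+P^C\|w\|,\qquad Y\lesssim\|w\|_{H^3}.
\end{equation}

Differentiate~\eqref{eq:w} in time and multiply by $-\Delta\dot w$. Since $\p_\nu\dot w=0$,
\begin{equation*}
\frac12\frac d{dt}Y^2+\mu\|\Delta\dot w\|^2=\int\p_j\dot w\cdot\p_j\big(\dot u\times\Delta w+\dot w\times H+w\times\dot H\big)-\mu\int\Delta\dot w\cdot\dot R .
\end{equation*}
Write $\p_j\dot u=\p_j\dot v+\p_j\dot w$. The triple products which contain $\p_j\dot w$ twice vanish. All other terms in the first integral are $\lesssim|\nabla\dot w|\,[w]$, except for $\p_j\dot w\cdot(\dot u\times\p_j\Delta w)$. Here we use that $\dot u\perp u$ and that three vectors orthogonal to $u$ have zero triple product. By~\eqref{eq:normal},
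\begin{equation*}
|\p_j\dot w\cdot(\dot u\times\p_j\Delta w)|\lesssim(1+[w])\,[w]\,\big(|\nabla\dot w|+|\nabla\Delta w|\big).
\end{equation*}
In two dimensions, $\|[w]\|_{L^4}^2\le C\|w\|_{H^2}\|w\|_{H^3}\le C\|w\|_{H^2}$. Altogether,
\begin{equation*}
\frac d{dt}Y^2\lesssim\|w\|_{H^3}\|w\|_{H^2}+\mu\|w\|_{H^3}^2 .
\end{equation*}
By interpolation,~\eqref{eq:equiv}, and the smallness of $\mu$, we arrive at $\frac d{dt}Y^2\le CY^2+P^C\|w\|^2$. Gr\"onwall's inequality and~\eqref{eq:equiv} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $N_k=2^k$. Set $C_3=C_1C_2+1$ and $M=2C_3$. Let $k_0$ be large, depending on $\Omega$ and $\delta$, and let $T=t_{k_0}$.

\medskip
\emph{Step 1. Approximate solutions}. Fix $n\ge k_0$ and $\mu=\eps_n$. We construct a background $(v,h)$ and a solution $u$ of~\eqref{eq:damped} on $[0,T]$ such that $w=u-v$ and $\psi=w\cdot E$ satisfy
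\begin{equation}\label{eq:induction}
\|\psi(t_k)\|\ge\frac{\eps_k}{2C_0},\qquad\sup_{I_k}\|w\|\le2C_0\eps_k,\qquad\sup_{I_k}\|w\|_{H^3}\le N_k^{C_3}\eps_k
\end{equation}
for $k_0\le k\le n+1$. On $[0,t_{n+1}]$, we take $(v,h)=(e_3,0)$ and let $u$ be a constant near $e_3$ with $\|\psi\|=\eps_{n+1}$. This gives~\eqref{eq:induction} for $k=n+1$.

Suppose that the construction has reached time $t_{k+1}$. Put
\begin{equation*}
a=\frac{\psi(t_{k+1})}{\|\psi(t_{k+1})\|},\qquad\Gamma=\frac{\eps_k}{\|\psi(t_{k+1})\|}.
\end{equation*}
By~\eqref{eq:induction} at level $k+1$, we have $\|a\|_{H^1}\le N_k^M$, $C_0\le\Gamma\le e^{8k^5}$, and $\|w(t_{k+1})\|_{H^3}\le\eps_k$. Let $(v,h)$ on $I_k$ be given by Proposition~\ref{pro:amplify}, and continue $u$ into $I_k$ for as long as
\begin{equation}\label{eq:boot2}
\|w\|\le3C_0\eps_k,\qquad\|w\|_{H^3}\le1 .
\end{equation}
On this time interval, Lemma~\ref{lem:H3} with $P=N_k^{C_1}$ gives $\|w\|_{H^3}\le N_k^{C_3}\eps_k$, which improves the second bound in~\eqref{eq:boot2}.

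To improve the first, we compare with the linearized equation. Since $|u|=|v|=1$, the normal component of $w$ is $w\cdot v=-|w|^2/2$. For a scalar $q$, the left-hand side of~\eqref{eq:frame} evaluated at $qv$ is bounded by $N_k^C(|q|+|\nabla q|)$. Apply~\eqref{eq:frame} to the tangential part of $w$, and use~\eqref{eq:w} with $u\times\Delta w=v\times\Delta w+w\times\Delta w$. We obtain $\p_\nu\psi=0$ and
\begin{equation*}
\|i\p_t\psi-\cL\psi\|\le N_k^C\big(\|w\|_{H^2}^2+\mu\|w\|_{H^2}\big)\le N_k^{C}\eps_k^2 .
\end{equation*}
By~\eqref{eq:L2} and~\eqref{eq:crude}, the operators $S(t,t')$ on $I_k$ have $L^2$ norm at most $e^{C_1k^{11/2}}$. Duhamel's formula therefore yields
\begin{equation*}
\|\psi(t)-S(t,t_{k+1})\psi(t_{k+1})\|\le e^{C_1k^{11/2}}N_k^C\eps_k^2\le\eps_k^{3/2}.
\end{equation*}
Together with~\eqref{eq:gain}, this gives $\|w\|\le\|\psi\|+\|w\|_{L^4}^2\le2C_0\eps_k$. So neither bound in~\eqref{eq:boot2} is ever saturated, and $u$ exists on all of $I_k$. The lower bound in~\eqref{eq:gain} gives $\|\psi(t_k)\|\ge\eps_k/C_0-\eps_k^{3/2}$. This proves~\eqref{eq:induction}.

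\medskip
\emph{Step 2. Passage to the limit}. Denote the objects of Step~1 by $v^n,h^n,w^n$. On each $I_k$, the backgrounds lie in a compact subset of $C^\infty$. The differences $w^n$ are bounded there in $L^\infty_tH^3_x$, and by~\eqref{eq:w} their time derivatives are bounded in $L^\infty_tH^1_x$. Along a diagonal subsequence, we therefore have
\begin{equation*}
(v^n,h^n)\to(\bar u,h)\ \text{ in }C^\infty(\overline\Omega\times I_k),\qquad w^n\to w\ \text{ in }C(I_k;H^2)
\end{equation*}
for every $k\ge k_0$. The damping tends to zero, so $\bar u$ and $u:=\bar u+w$ are $S^2$-valued solutions of~\eqref{eq:LL} on $(0,T]$ with the same field $h$. The pair $(\bar u,h)$ is smooth for $t>0$, and~\eqref{eq:cost} and~\eqref{eq:induction} pass to the limit.

In particular, $\|h\|_{L^1_tH^r_x}\le\sum_{k\ge k_0}2^{-k/400}\le\delta$, and $\bar u(t)\to e_3$ in $H^r$ as $t\to0$. Since $t_k$ is comparable to $1/k$, the norm $\|w(t)\|_{H^3}$ vanishes to infinite order at $t=0$. Thus both solutions belong to $C([0,T];H^r)$ and have initial datum $e_3$. For positive times they are bounded in $H^3$ on compact intervals, which justifies the energy equality there. It extends to $t=0$ by continuity in $H^1$. Finally, $\|u(t_k)-\bar u(t_k)\|\ge\eps_k/(2C_0)$ for all $k\ge k_0$, and $t_k\to0$.
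\end{proof}

\end{document}
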